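\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Assumption (A)}

\def\Om{\Omega}
\def\tOm{\widetilde\Omega}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\cC{\mathcal C}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\wt{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[On the Laplace spectrum of conical drums]{On the Laplace spectrum of analytic strictly convex drums with a conical point}
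\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a flat cone whose angle is an irrational multiple of $\pi$, every analytic strictly convex domain containing the apex can be recovered, within this class, from its Dirichlet spectrum and even from its heat invariants. The domain is not assumed to be symmetric, generic or close to a disc.
\end{abstract}

\maketitle

\section{Introduction}

A bounded domain can serve as a billiard table or as the head of a drum. As a table it produces a list of lengths, those of its periodic trajectories. As a drum it produces a list of frequencies. The basic inverse problem is to decide whether the shape can be read back from such a list. For frequencies this is the question of Kac \cite{Kac}.

The two lists are tied together. By a theorem of Andersson and Melrose \cite{AM}, the wave trace of a strictly convex domain can be singular at a positive time only if this time is the length of a periodic trajectory or a multiple of the perimeter. Much of what is known about either problem comes from decoding the information carried by periodic orbits. Marvizi and Melrose \cite{MM} did this for orbits close to the boundary. Huang, Kaloshin and Sorrentino \cite{HKS} showed that, for a generic table, the marked length spectrum contains the eigenvalues of all Aubry--Mather periodic orbits.

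To pass from such invariants to the shape itself is much harder. Gordon, Webb and Wolpert \cite{GWW} found isospectral polygons that are not congruent. For smooth domains Sarnak \cite{Sarnak} conjectured that isospectral classes are finite. Colin de Verdi\`ere \cite{CdV}, for lengths, and Zelditch \cite{Zel}, for frequencies, recovered analytic domains with reflection symmetries, under non-degeneracy conditions on an orbit of period two. De Simoi, Kaloshin and Wei \cite{DKW} excluded isospectral deformations of symmetric tables close to a disc, and Hezari and Zelditch \cite{HZ} showed that ellipses of small eccentricity are determined by their spectrum.

Among the most recent works, the preprint \cite{OAI} gives a proof of Birkhoff's conjecture near the boundary, and Zhou \cite{Zhou} shows that the spectrum of a smooth strictly convex plane domain tells whether it is analytic. In the opposite direction, Hu, Shi and Tang \cite{HST} construct non-congruent analytic strictly convex domains with the same Steklov spectrum.

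The determination and rigidity results just listed require a symmetry, a generic condition or closeness to a model. Here we give a setting where Kac's question has a positive answer for \emph{every} analytic strictly convex shape. It differs from the classical one by a single conical point, whose angle may be as close to $2\pi$ as one wishes.

\begin{definition}[{\bf Conical drum}]
For $c>0$, let $\cC_c$ be the flat cone of angle $2\pi c$, with metric $dr^2+r^2d\vartheta^2$, $\vartheta\in\R/2\pi c\Z$. An \emph{analytic strictly convex drum} on $\cC_c$ is a domain $\Om=\{r<r_\Om(\vartheta)\}$, with $r_\Om$ positive and real analytic, whose boundary has everywhere positive curvature.
\end{definition}

The plane is $\cC_1$. We write $\Delta$ for the non-negative Laplacian with Dirichlet condition (the Friedrichs extension), and $\lambda_1\le\lambda_2\le\dots$ for its eigenvalues. The \emph{heat invariants} $a_j(\Om)$ are defined by
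\[
H(\tau)=\sum_k e^{-\tau\lambda_k}\sim\sum_{j\ge0}a_j(\Om)\,\tau^{(j-2)/2},\qquad \tau\to0^+ .
\]
Apart from the area, and from a constant that the apex adds to $a_2$, they are boundary integrals of polynomials in the curvature and its derivatives (see \cite{Cheeger} for the apex).

\subsection{Main result}

\begin{maintheorem}
Let $\Om\subset\cC_c$ and $\tOm\subset\cC_{\tilde c}$ be analytic strictly convex drums, with $c$ irrational. Suppose that one of the following holds:
\begin{enumerate}
\item their Dirichlet spectra coincide with multiplicities, possibly after finitely many eigenvalues are deleted from each;
\item $a_j(\Om)=a_j(\tOm)$ for all but finitely many $j$.
\end{enumerate}
Then $\tilde c=c$, and $\tOm$ is the image of $\Om$ under a rotation or a reflection of the cone.
\end{maintheorem}

The metric $|x|^\alpha|dx|^2$ on $\R^2$ is a cone with $c=1+\alpha/2$. In this metric a curve with Euclidean curvature $\kappa$ and outer normal $N$ has curvature $|x|^{-\alpha/2}\big(\kappa+\frac\alpha2\langle x,N\rangle|x|^{-2}\big)$. So the theorem contains a statement about plane membranes of variable density.

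\begin{corollary}
Fix an irrational number $\alpha>0$, however small. Consider bounded convex plane domains with analytic boundary that contain the origin. Each of them is determined in this class, up to $O(2)$, by the eigenvalues of
\[
u_{x_1x_1}+u_{x_2x_2}+\lambda|x|^\alpha u=0\ \text{ in }\Om,\qquad u|_{\partial\Om}=0 .
\]
\end{corollary}

\begin{remark}
We do not settle the homogeneous plane membrane, that is, the case $c=1$. Remark \ref{rm:plane} explains where the argument stops for rational $c$.
\end{remark}

\begin{remark}
Under hypothesis (2), analyticity cannot be weakened to smoothness. Put two small disjoint smooth bumps on a circle centred at the apex, and slide one of them: no heat invariant changes. Buhovsky and Kaloshin \cite{BK} gave examples of the same nature for the invariants of \cite{MM}.
\end{remark}

\begin{remark}
In \cite{HKS} new invariants are found in the exponentially small corrections to an asymptotic formula. We also look beyond all orders of an expansion, but we first move to a space without periodic orbits, the universal cover of the exterior of the drum. Several tools are borrowed. That periodic orbits govern the divergence of the heat series is an idea of Berry and Howls \cite{BH}. Complex scaling goes back to \cite{AC}, and scaling along the normals of a convex obstacle to \cite{SZ}. The role of capacity in low energy scattering is described in \cite{CD}, and the relation between static scattering data and the Riemann map in \cite{KLL}.
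\end{remark}

\noindent{\bf Organization of the article.}
Section \ref{sec2} introduces the exterior trace of a drum. Section \ref{sec3} shows that the spectrum determines it, and Section \ref{sec4} writes it in terms of a determinant. Section \ref{sec5} studies this determinant at low energy, and Section \ref{sec6} completes the proof. The main steps are these.
\begin{itemize}
\item The exterior trace has the same asymptotic series as an interior one, up to signs. For an analytic convex curve, the series determines the function.
\item At low energy the exterior trace involves two kinds of powers. When $c$ is irrational they can be told apart, and one kind depends only on the exterior Riemann map.
\item In this way one obtains the moduli of the Laurent coefficients of all real powers of the Riemann map.
\item These moduli determine the map up to rotation and reflection.
\end{itemize}

\section{The drum and its exterior}\label{sec2}

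Let $\Gamma=\partial\Om$, with arclength $s$, length $\ell$, curvature $\kappa(s)$ and outer normal $N$. Put $h(s)=\langle r\partial_r,N\rangle>0$.

Attach to $\Om$ the half-cylinder $\Gamma\times[0,\infty)$ with the metric
\[
dz^2+J^2ds^2,\qquad J=1+z\kappa(s).
\]
The result is complete, and following outer normals maps it to $\cC_c$ by a local isometry. Since $h>0$, the apex has only one preimage, so the map is an isometry. Thus the universal cover of the exterior of $\Om$ is the half-plane
\[
X=\{(s,z): s\in\R,\ z>0\}
\]
with this metric.

\begin{definition}\label{def:density}
Let $Y$ be $\Om$ or $X$, let $z$ be the distance to the boundary, and let $G=(\Delta+\mu^2)^{-1}$ with $\re\mu>0$. By elliptic regularity $G^2$ maps $L^2$ to $H^4$ near each boundary point $s$. So there is a unique $k_{s,\mu}\in L^2(Y)$ with
\[
\partial_z(G^2f)(s)=\int_Y k_{s,\mu}\,f\qquad\text{for all }f\in L^2(Y).
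\]
The \emph{density} at $s$ is $d_Y(s,\mu)=\int_Y k_{s,\mu}^2$, with no complex conjugation. The \emph{exterior trace} of $\Om$ is
\[
\cX_\Om(\mu)=\int_0^\ell h(s)\,d_X(s,\mu)\,ds .
\]
\end{definition}

Equivalently, $d_Y$ is the derivative $\partial_z\partial_{z'}$ of the kernel of $G^4$, with both points at $s$. We have $k_{s,\mu}=(\Delta+1)^2G^2k_{s,1}$. By the spectral theorem, $\cX_\Om$ is therefore holomorphic for $\re\mu>0$ and polynomially bounded for $\re\mu\ge1$.

A real normalized eigenfunction of $\Om$ satisfies Rellich's identity \cite{Rellich}
\[
\int_\Gamma h\,(\partial_Nu_k)^2\,ds=2\lambda_k .
\]
The usual proof, with the multiplier $r\partial_r$, applies on the cone, because $u_k$ is bounded and $r|\nabla u_k|\to0$ at the apex. Hence
\begin{equation}\label{rellich}
\cZ_\Om(\mu):=\int_0^\ell h\,d_\Om\,ds=\sum_k\frac{2\lambda_k}{(\lambda_k+\mu^2)^4}
=\frac13\int_0^\infty\big(\tau^3e^{-\mu^2\tau}\big)'H(\tau)\,d\tau .
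\end{equation}
So each of the hypotheses (1) and (2) implies the following one.

\begin{assumption}
There is a rational function $\varrho$ such that, as $\mu\to+\infty$,
\[
\cZ_\Om(\mu)-\cZ_{\tOm}(\mu)=\varrho(\mu)+O(\mu^{-n})\qquad\text{for every }n .
\]
\end{assumption}

From now on we fix two analytic strictly convex drums satisfying (A). A tilde marks the objects attached to $\tOm$. After a common dilation, the closures of both drums lie in $\{r<1\}$.

\section{Recovering the exterior trace}\label{sec3}

This section is devoted to the following result, which holds for all cone angles.

\begin{theorem}\label{thm:link}
For $\re\mu>0$ we have $\cX_\Om(\mu)-\cX_{\tOm}(\mu)=\varrho(-\mu)$.
\end{theorem}

Fix a boundary point $s_0$. All estimates will be uniform in $s_0$. Substitute
\[
s=s_0+\eps\beta\xi,\qquad z=\eps\alpha\eta,\qquad \mu=\omega/\eps .
\]
The bilinear form of $\Delta+\mu^2$ on $X$ becomes
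\begin{equation}\label{form}
\iint\Big(\frac{\alpha}{\beta J}\,u_\xi v_\xi+\frac{\beta J}{\alpha}\,u_\eta v_\eta+\omega^2\alpha\beta J\,uv\Big)\,d\xi\,d\eta,
\end{equation}
where $J=1+\eps\alpha\eta\,\kappa(s_0+\eps\beta\xi)$. Densities for this form are defined as in Definition \ref{def:density}, at the origin, with area element $\alpha\beta J\,d\xi\,d\eta$ and normal derivative $\alpha^{-1}\partial_\eta$. For positive parameters, the density on the half-plane is $\eps^{-4}d_X(s_0,\omega/\eps)$.

We now let $p=(\alpha,\beta,\omega)$ be complex, in the set $\cP$ given by
\[
|\arg\alpha-\arg\beta|<\tfrac\pi2,\qquad|\arg\omega+\arg\alpha|<\tfrac\pi2,\qquad|\arg\omega+\arg\beta|<\tfrac\pi2 .
\]
We parametrize $\cP$ by logarithms, so that it is convex. For $p\in\cP$ and $\eps=0$, the three coefficients of \eqref{form} lie in an open half-plane with $0$ on its boundary.

Let $p$ range over a compact subset of $\cP$, and let $b_0>0$ be small. For $R\ge8$ and complex $|\eps|\le4b_0/R$, the function $J$ is close to $1$ on the box
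\[
\Pi_R=(-R,R)\times(0,R),
\]
and its derivatives are bounded. After multiplication by a constant of modulus one, the three coefficients have real parts bounded below by a positive number. By the Lax--Milgram lemma and elliptic regularity, the Dirichlet problem on $\Pi_R$ has a density $F_R(\eps)$. It is holomorphic in $(\eps,p)$ and bounded independently of $R$.

\begin{lemma}\label{lem:local}
Consider an elliptic Dirichlet problem on a surface that contains $\Pi_R$, with the bottom side of $\Pi_R$ on its boundary. Suppose that the problem is given by \eqref{form} on $\Pi_R$, and that its solution operator $G$ has norm at most $M\ge1$ on $L^2$. Then its density at the origin is $F_R(\eps)+O(M^4e^{-bR})$, for a constant $b>0$.
\end{lemma}

\begin{proof}
All norms are $L^2$ norms, for the modulus of the area element. Let $w$ vanish on the bottom side and solve the equation in $\Pi_R$ with right-hand side $g$. Test it against $\psi^2\bar w$, where
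\[
\psi=e^{-4b\max(|\xi|,\eta)}-e^{-4bR}.
\]
We have $|\nabla\psi|\le4b(\psi+e^{-4bR})$. So for small $b$ coercivity gives
\begin{equation}\label{agmon}
\|\psi w\|_{\Pi_R}\le C\big(e^{-4bR}\|w\|_{\Pi_R}+\|\psi g\|_{\Pi_R}\big).
\end{equation}

Let $G_R$ be the solution operator of the box. For $\|f\|=1$ and $i=1,2$, put $w_i=G^if-G_R^i(f|_{\Pi_R})$. Then $w_1$ solves the homogeneous equation, and $w_2$ the equation with right-hand side $w_1$. Apply \eqref{agmon} to $w_1$, and then to $w_2$ with $R/2$ in place of $R$. This gives
\[
\|w_1\|_{\Pi_{R/2}}\le CMe^{-2bR},\qquad\|w_2\|_{\Pi_2}\le CM^2e^{-2bR}.
\]
By elliptic regularity, $|\partial_\eta w_2(0,0)|\le CM^2e^{-2bR}$. Hence the two functions $k$ of Definition \ref{def:density} differ by $O(M^2e^{-2bR})$ in $L^2$, the one for the box being extended by zero. The latter is bounded in $L^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:series}
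There are functions $d_j(s)$ such that
\begin{equation}\label{interior}
d_\Om(s,\mu)\sim\sum_{j\ge0}d_j(s)\,(-\mu)^{-4-j}\qquad(\mu\to+\infty).
\end{equation}
Moreover, there is $b_1>0$ such that, for small $\eps>0$, $R=b_0/\eps$ and $n\le b_1R$,
\begin{equation}\label{gevrey}
F_R(\eps)=\sum_{j<n}d_j(s_0)\,\omega^{-4-j}\eps^j+O(2^{-n}),
\end{equation}
uniformly in $n$ and $p$.
\end{lemma}

\begin{proof}
If $R\le R'\le2R$, Lemma \ref{lem:local} gives $F_R-F_{R'}=O(e^{-bR})$ on the disc of radius $2b_0/R$. By Cauchy's inequalities, the Taylor coefficients $F_{R,j}$ converge as $R\to\infty$. The limits $F_j(p)$ are holomorphic on $\cP$, and
\[
|F_{R,j}-F_j|\le C\sum_{i\ge0}e^{-b2^iR}\Big(\frac{2^iR}{2b_0}\Big)^j\le Ce^{-bR/2}\Big(\frac R{2b_0}\Big)^j
\qquad(j\le b_1R),
\]
provided $b_1$ is small. We also have $|F_{R,j}|\le C(R/4b_0)^j$. For $R=b_0/\eps$ these bounds give
\[
F_R(\eps)=\sum_{j<n}F_j\eps^j+O(4^{-n})+O(e^{-bR/2})=\sum_{j<n}F_j\eps^j+O(2^{-n}).
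\]
For $R=|\eps|^{-1/2}$ they show that $\sum F_j\eps^j$ is the asymptotic expansion of $F_R(\eps)$ as $\eps\to0$.

Take $p$ and $\eps$ positive, and apply Lemma \ref{lem:local} to $X$ with $R=\eps^{-1/2}$. We get
\[
d_X(s_0,\mu)\sim\sum_jF_j(p)\,\omega^{4+j}\mu^{-4-j}.
\]
The left side does not depend on $p$. Hence $F_j(p)=\omega^{-4-j}d_j(s_0)$ for positive $p$, and then on all of $\cP$ by analytic continuation. This proves \eqref{gevrey}.

Inside $\Om$, near $\Gamma$, the metric has $J=1-z\kappa(s)$. The substitution $z=\eta/\mu$, $s=s_0-\xi/\mu$ leads to \eqref{form} with $p=(1,1,1)$ and $\eps=-1/\mu$. So Lemma \ref{lem:local}, applied to $\Om$, gives \eqref{interior}.
\end{proof}

The next lemma is where convexity is used.

\begin{lemma}\label{lem:scaling}
Let $\re\mu\ge1$ and $\varphi=\arg\mu\in[\frac\pi3,\frac\pi2)$, with $|\mu|$ large. Put
\[
\eps=|\mu|^{-1},\qquad R=b_0|\mu|,\qquad p=\big(e^{-i\pi/4},\,1-i\tan\tfrac\pi{16},\,e^{i\varphi}\big).
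\]
Then $d_X(s_0,\mu)=\eps^4F_R(\eps)+O(e^{-bR})$.
\end{lemma}

\begin{proof}
These values of $p$ lie in a compact subset of $\cP$. Take $b_0$ so small that $\kappa$ is holomorphic and non-zero near the strip $|\im s|\le2b_0$, with $|\arg\kappa|\le\pi/16$ there. Choose a smooth function $\chi$, constant near $\pm\infty$, with
\[
\chi(x)=x\ \text{ for }|x|\le b_0,\qquad0\le\chi'\le1,\qquad|\chi|\le2b_0 .
\]
Put $g(x)=x+(\beta-1)\chi(x)$ and substitute $s=s_0+g(\eps\xi)$, $z=\eps\alpha\eta$. We obtain the form \eqref{form} on the whole half-plane, with $g'(\eps\xi)$ in place of $\beta$ and with
\[
J=1+\eps\alpha\eta\,\kappa\big(s_0+g(\eps\xi)\big).
\]
On $\Pi_R$ it is exactly the form of the box. For positive $\alpha,\beta$ we have only changed variables, so the density is $\eps^{-4}d_X(s_0,\mu)$.

Keep $\mu$ fixed and move $(\alpha,\beta)$ from $(1,1)$ in two stages. First let $\alpha=e^{-i\theta}$, with $\theta$ going from $0$ to $\pi/4$. Then move $\beta$ on a segment from $1$ to $1-i\tan\frac\pi{16}$. Put $\psi=-\arg(g'J)$. In the first stage $0\le\psi\le\theta$, and in the second $0\le\psi\le\frac\pi4+\frac\pi{16}+\frac\pi{16}$. So throughout
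\[
0\le\psi\le2\theta\le2\varphi .
\]
The arguments of the three coefficients are
\[
\psi-\theta,\qquad\theta-\psi,\qquad2\varphi-\theta-\psi .
\]
They all lie in $[-\theta,2\varphi-\theta]$, an interval of length $2\varphi<\pi$. The moduli of the coefficients are uniformly comparable to those for $\alpha=\beta=1$. So the forms have a common domain. Multiplied by $e^{i(\theta-\varphi)}$, they are coercive with a constant comparable to $\cos\varphi\ge\eps$. In particular $\|G\|\le C/\eps$.

The forms depend holomorphically on $(\alpha,\beta)$ and remain invertible near the path. Hence the density is holomorphic there. It is constant for positive $\alpha,\beta$, so it is constant along the path. At the endpoint we apply Lemma \ref{lem:local} with $M=C/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
By (A) and \eqref{interior}, the Laurent series of $\varrho(-\mu)$ at infinity is
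\[
\sum_j\Big(\int h\,d_j\,ds-\int\tilde h\,\tilde d_j\,ds\Big)\mu^{-4-j}.
\]
Choose $\mu_0\ge1$ larger than the moduli of the poles of $\varrho$. The function
\[
f(\mu)=\cX_\Om(\mu)-\cX_{\tOm}(\mu)-\varrho(-\mu)
\]
is holomorphic and polynomially bounded for $\re\mu\ge\mu_0$. Apply Lemma \ref{lem:scaling} and \eqref{gevrey} to both drums, with $n$ the integer part of a small multiple of $|\mu|$. We find $f(\mu_0+iv)=O(e^{-b'v})$ as $v\to+\infty$, for some $b'>0$.

Divide $f$ by a power of $\mu$ to make it bounded. A bounded holomorphic function on a half-plane, if not identically zero, satisfies $\int\log|f|\,(1+v^2)^{-1}dv>-\infty$ on the boundary line. Therefore $f=0$.
\end{proof}

\section{The exterior trace as a determinant}\label{sec4}

On $X$ we also use the polar coordinates $(r,\vartheta)$, with $\vartheta\in\R$. For real $m$, let $L^2_m$ be the space of functions on the line $r=1$ such that
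\[
f(\vartheta+2\pi c)=e^{2\pi im}f(\vartheta),
\]
with the $L^2$ norm over a period. It has an orthonormal basis $e_n$, $n\in\Z$, proportional to $e^{i(m+n)\vartheta/c}$. Put
\[
\nu_n=\frac{m+n}c\quad(n\ge0),\qquad\nu_n=-\frac{m+n}c\quad(n<0).
\]
We write $\nu$ for the diagonal operator with these entries.

Let $X_0=X\cap\{r<1\}$. Given $f$, let $u_f$ solve $(\Delta+\mu^2)u=0$ in $X_0$, with the same quasi-periodicity, with $u=0$ over $\Gamma$ and $u=f$ on $r=1$. Set
\[
Af=\partial_ru_f|_{r=1},\qquad Bf=\partial_zu_f|_{\Gamma}.
\]
For real $m$ and $\mu\ge0$, the operator $A$ is positive definite. In terms of modified Bessel functions, define the diagonal operators
\[
A_0=\frac{\mu I_\nu'(\mu)}{I_\nu(\mu)},\qquad K=-\frac{\mu K_\nu'(\mu)}{K_\nu(\mu)},\qquad E=(A_0+K)^{-1}=I_\nu(\mu)K_\nu(\mu).
\]
Here $K$ is the Dirichlet-to-Neumann operator of $\{r>1\}$. Finally put
\[
W=A-A_0,\qquad D(m,\mu)=\det(1+EW)=\det\big(E(A+K)\big).
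\]

Let $\cM=\{-\delta_0\le\re m\le\frac34,\ |\im m|\le\delta_0\}$, with $\delta_0$ small. After removing the factor $e^{im\vartheta/c}$, the problem for $u_f$ is a holomorphic family of Dirichlet problems on a compact annulus. It is coercive for $m\in\cM$ and small complex $\mu$. So $W$ is holomorphic in $(m,\mu^2)$ there. Moreover
\begin{equation}\label{decay}
|W_{nn'}|\le Cq^{|n|+|n'|}\qquad\text{for some }q<1 .
\end{equation}
Indeed, $v_n=I_{\nu_n}(\mu r)e_n/I_{\nu_n}(\mu)$ and its derivatives are exponentially small in $|n|$ on $\Gamma$, and $u_{e_n}-v_n$ vanishes on $r=1$. Green's formula expresses $W_{nn'}$ as an integral over $\Gamma$ that pairs $u_{e_n}-v_n$ with $v_{n'}(r,-\vartheta)$. This gives \eqref{decay}.

Thus, for small $\mu>0$, the determinant $D$ is holomorphic in $m\in\cM$ and positive for $0\le m\le\frac34$. We set
\[
\mathcal I_\Om(\mu)=\int_0^{1/2}\log D(m,\mu)\,dm .
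\]

\begin{proposition}\label{prop:det}
The function $\cX_\Om+\frac13\,\partial_{\mu^2}^3\big(\mu\partial_\mu\mathcal I_\Om\big)$ extends to a holomorphic function of $\mu^2$ near $0$.
\end{proposition}

\begin{proof}
The resolvent kernel of $X$ is the integral over $0<m<1$ of the quasi-periodic ones. The same holds for the Dirichlet resolvent of $X_0$. For each $m$, the two resolvents differ on $X_0$ by $P(A+K)^{-1}P^*$, where $Pf=u_f$. This is seen by matching normal derivatives on $r=1$. The difference has a smooth kernel near $\Gamma$.

We have $G^4=-\frac16\partial_{\mu^2}^3G$, and complex conjugation exchanges $m$ and $1-m$. With $M=(A+K)^{-1}$ we therefore get
\begin{equation}\label{krein}
\cX_\Om=\int_0^\ell h\,d_{X_0}\,ds-\frac13\,\partial_{\mu^2}^3\int_0^{1/2}\Tr\big(MB^*hB\big)\,dm .
\end{equation}
The first term is holomorphic in $\mu^2$ near $0$, since the Dirichlet Laplacian of the strip $X_0$ is strictly positive.

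The function $w=(r\partial_r-\mu\partial_\mu)u_f$ solves the same equation as $u_f$. On $\Gamma$ it equals $hBf$. On $r=1$ we have
\[
w=Af,\qquad\partial_rw=(V-\mu\partial_\mu A)f,\qquad\text{where }V=\nu^2+\mu^2 .
\]
Green's formula for $w$ and $\overline{u_g}$, with $g$ arbitrary, gives
\[
B^*hB=\mu\partial_\mu A+A^2-V .
\]
Bessel's equation gives $\mu\partial_\mu A_0=V-A_0^2$ and $\mu\partial_\mu K=K^2-V$. Consequently
\[
B^*hB=\mu\partial_\mu W+A_0W+WA_0+W^2,\qquad\mu\partial_\mu E=E(A_0-K).
\]
Since $M=(1+EW)^{-1}E$, the second identity yields
\[
\mu\partial_\mu\log D=\Tr M\big(\mu\partial_\mu W+(A_0-K)W\big).
\]
As $A_0$ and $E$ commute, both $\Tr(MWA_0)$ and $\Tr(MA_0W)$ equal $\Tr\big(A_0EW(1+EW)^{-1}\big)$. Hence
\[
\Tr(MB^*hB)-\mu\partial_\mu\log D=\Tr\big(M(K+A_0+W)W\big)=\Tr W .
\]
The last trace is holomorphic in $\mu^2$, uniformly in $m$. We conclude by \eqref{krein}.
\end{proof}

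From here on we write
\[
t=\mu/2,\qquad L=\log(1/t).
\]
The letter $\eta$ will denote small positive exponents.

\begin{corollary}\label{cor:nolog}
Suppose that $\mathcal I_\Om-\mathcal I_{\tOm}$ is a finite linear combination of real powers of $t$, plus $t^\sigma f(t)$, where $f(t)\to0$ as $t\to0^+$. Then $f(t)=O(t^\eta)$ for some $\eta>0$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:link} and Proposition \ref{prop:det}, $\partial_{\mu^2}^3\mu\partial_\mu(\mathcal I_\Om-\mathcal I_{\tOm})$ is meromorphic at $\mu=0$. Integrating four times, we get
\[
\mathcal I_\Om-\mathcal I_{\tOm}=g_0(t)+g_1(t)L+g_2(t)L^2,
\]
with $g_i$ meromorphic at $0$. So $f$ is either zero or asymptotic to a power of $t$ times a non-zero polynomial in $L$. Since $f\to0$, that power is positive.
\end{proof}

Thus no negative power of $L$ can occur. This is the only consequence of (A) that we shall use.

\section{The low energy expansion}\label{sec5}

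Put $\gamma(\nu)=\Gamma(1-\nu)/\Gamma(1+\nu)$, with Euler's Gamma function. Let
\[
i_\nu=\Gamma(1+\nu)\,t^{-\nu}I_\nu(\mu)=1+\frac{t^2}{1+\nu}+\dots,
\]
a power series in $t^2$. From \cite[10.27.4 and 10.32.16]{DLMF} we have
\begin{align}
E_n&=\frac{i_{\nu_n}i_{-\nu_n}-\Lambda_n\,i_{\nu_n}^2}{2\nu_n},\qquad\Lambda_n=\gamma(\nu_n)\,t^{2\nu_n},\label{E1}\\
E_n&=\int_0^\infty J_0(2\mu\sinh x)\,e^{-2\nu_nx}\,dx\qquad(\re\nu_n>0).\label{E2}
\end{align}
In terms of the variable
\[
y=t^{2m/c},
\]
we have $\Lambda_n=\gamma(\nu_n)\,t^{2|n|/c}\,y^{\pm1}$, with the upper sign for $n\ge0$.

\subsection{The static part}

Set $\mu=0$ in $W$ and in $i_{\pm\nu}$, but keep $\Lambda$. With $U=(2\nu)^{-1}W|_{\mu=0}$, the function $mD$ is then replaced by the formal expression
\begin{equation}\label{static}
m\det\big(1+(1-\Lambda)U\big)=\rho(m)\det(1-\Lambda T),
\end{equation}
where
\[
\rho(m)=m\det(1+U),\qquad T=U(1+U)^{-1}.
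\]
Here $1+U=(2\nu)^{-1}(A+\nu)$. The factor $m$ cancels the pole of $\nu_0^{-1}$, and $A+\nu$ is positive definite even at $m=0$. So $\rho$ is holomorphic on $\cM$ and positive on $[0,\frac34]$.

The matrix $T$ can be computed from a conformal map. The coordinate $\zeta=r^{1/c}e^{i\vartheta/c}$ identifies the cone conformally with $\C$. Write the Riemann map from the exterior of $\Om$ onto $\{|w|>1\}$, near infinity, as
\begin{equation}\label{riemann}
w=\frac\zeta a\,\exp\phi\Big(\frac a\zeta\Big),\qquad a>0,\quad\phi(0)=0 .
\end{equation}
Define polynomials $p_k$ by
\[
e^{m\phi(x)}=\sum_{k\ge0}p_k(m)\,x^k .
\]

\begin{lemma}\label{lem:T}
For $0<m\le\frac34$ we have $T_{nn'}=a^{c\nu_n+c\nu_{n'}}\tau_{nn'}(m)$, where the $\tau_{nn'}$ are polynomials. Moreover
\[
\tau_{00}=1,\qquad\tau_{0,-k}\,\tau_{-k,0}=\frac{k-m}m\,|p_k(m)|^2\quad(k\ge1).
\]
\end{lemma}

\begin{proof}
For $\mu=0$, write $u_f=\sum(f^+_nr^{\nu_n}-f^-_nr^{-\nu_n})e_n$ near $r=1$. Then $f^+=(1+U)f$ and $f^-=Uf$. So $T$ maps the growing part of a harmonic function vanishing on $\Gamma$ to minus its decaying part.

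Use $Z=\zeta/a$ in place of $\zeta$; this accounts for the powers of $a$. For $n\ge0$ the growing and decaying modes are $Z^{m+n}$ and $\bar Z^{-m-n}$. For $n<0$ they are $\bar Z^{-m-n}$ and $Z^{m+n}$. The harmonic functions
\[
w^{m+n}-\bar w^{-m-n},\qquad n\in\Z,
\]
vanish on $\Gamma$, and their coefficients in these modes are polynomials in $m$. The growing part of the $n$-th one is $\pm$ the $n$-th growing mode, plus finitely many modes of slower growth. Inverting this triangular system shows that the $\tau_{nn'}$ are polynomials.

For $n=0$ we have
\[
w^m-\bar w^{-m}=Z^m+\sum_{k\ge1}p_k(m)Z^{m-k}-\bar Z^{-m}\big(1+O(\bar Z^{-1})\big).
\]
Thus $\tau_{00}=1$ and $\tau_{-k,0}=-p_k(m)$. Finally $2\nu T=W(1+(2\nu)^{-1}W)^{-1}$ is self-adjoint, so $m\,\tau_{0,-k}=(k-m)\,\overline{\tau_{-k,0}}$.
\end{proof}

\subsection{The leading term}

Put $S(m)=\gamma(m/c)\,a^{2m}$, so that $\Lambda_0T_{00}=Sy$.

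\begin{proposition}\label{prop:lead}
We have $\tilde c=c$ and $\tilde a=a$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. By \eqref{E2}, $E_n=(2\nu_n)^{-1}+O(t^\eta)$ uniformly for $n\ne0$. In a complex neighbourhood of $[\delta,\frac12]$ this holds for $n=0$ as well, and so
\begin{equation}\label{away}
mD=\rho(m)+O(t^\eta)
\end{equation}
there. For $0<m\le\delta$, formula \eqref{E1} gives $mE_0=\frac c2(1-\Lambda_0)+O(mt^\eta)$. Since $D$ is affine in $E_0$, we obtain from \eqref{static}
\begin{equation}\label{near}
mD=\rho(m)(1-Sy)+O(mt^\eta).
\end{equation}
Also $1-Sy\ge m$ on this interval when $t$ is small.

Let $\gamma_E$ be Euler's constant and $L'=L-\gamma_E-c\log a$. Then $Sy=\exp(-2mL'/c+O(m^3))$. Hence
\[
\mathcal I_\Om=C+\int_0^\delta\log(1-Sy)\,dm+O(t^\eta)=C-\frac{\pi^2c}{12L'}+O(L^{-4}).
\]
By Corollary \ref{cor:nolog}, the coefficients of $L^{-1}$ and $L^{-2}$ are the same for both drums.
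\end{proof}

\subsection{The higher terms}

From now on we use that $c$ is irrational. Each element $\sigma$ of the discrete set
\[
\Sigma=\{2j+2l/c:\ j,l\in\Z_{\ge0}\}
\]
then determines $j$ and $l$.

\begin{lemma}\label{lem:exp}
For $m\in\cM$ there is an expansion
\[
mD(m,\mu)\sim\sum_{\sigma\in\Sigma}t^\sigma D_\sigma(m,y)\qquad(t\to0^+)
\]
with the following properties.
\begin{itemize}
\item[(i)] $D_\sigma$ is a Laurent polynomial in $y$, with powers between $-l$ and $l+1$. Its coefficients are holomorphic in $m$, except at finitely many real poles, different from $0$ and $\frac12$. Also $D_\sigma(0,1)=0$.
\item[(ii)] For every $N$, a finite part of the series has error $O(|m|t^N)$, locally uniformly outside a finite real set that contains neither $0$ nor $\frac12$.
\item[(iii)] The terms with $j=0$ form the expansion of \eqref{static}. In particular $D_0=\rho\,(1-Sy)$.
\end{itemize}
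\end{lemma}

\begin{proof}
Insert \eqref{E1} and the Taylor series of $W$ into the determinant. Fix the desired order. For finitely many $n$ we use the convergent series in \eqref{E1}. For the others $\re\nu_n$ is large, and \eqref{E2} gives a Taylor polynomial in $t^2$, with coefficients and remainder bounded uniformly in $n$. By \eqref{decay}, the rows $n\ne0$ of $EW$ are thus expanded in trace norm.

Since $D$ is affine in $E_0$, we have $mD=(mE_0)D'+mD''$, where $D'$ and $D''$ do not involve $E_0$ and have expansions of this kind. A term $t^\sigma y^k$ with $-l\le k\le l+1$ is $O(t^{\sigma/4-1})$ on $\cM$, so only finitely many terms matter at each order.

Poles arise only where some $\nu_n$ is a positive integer. As $c$ is irrational, this does not happen at $m=0$ or $m=\frac12$. By \eqref{E1}, each coefficient of $mE_0$ vanishes at $(m,y)=(0,1)$, and therefore so does $D_\sigma$. The error is then holomorphic near $m=0$ and vanishes there, which gives the factor $|m|$. Item (iii) holds by construction.
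\end{proof}

By Proposition \ref{prop:lead}, the two drums have the same $\Sigma$, $y$ and $S$. Put $Q=D/\wt D$. Formal division defines rational functions $Q_\sigma(m,y)$ of $y$ such that
\begin{equation}\label{division}
\sum t^\sigma D_\sigma=\Big(\sum t^\sigma Q_\sigma\Big)\Big(\sum t^\sigma\wt D_\sigma\Big).
\end{equation}
They are $O(y^{-l})$ at $y=0$ and $O(y^l)$ at $y=\infty$.

\begin{theorem}\label{thm:Q}
Every $Q_\sigma$ is independent of $y$.
\end{theorem}

\begin{proof}
\emph{Step 1: symmetries.} For real $m$ we have $Q=\det\big((\wt A+K)^{-1}(A+K)\big)$. This depends only on the space $L^2_m$, and it is unchanged by complex conjugation. Hence
\[
Q(m,\mu)=Q(1-m,\mu),\qquad Q(m,\mu)=Q(-m,\mu),
\]
whenever the arguments lie in $\cM$.

Write $Q_\sigma=\sum_kq_{\sigma,k}(m)y^k$ near $y=0$, and put $q_{\sigma,k}=0$ for $\sigma\notin\Sigma$. For real $m\notin\Q+\Q c$, the exponent $\sigma+2km/c$ of $t^\sigma y^k$ determines $\sigma$ and $k$. So we may compare asymptotic expansions term by term. This gives
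\begin{equation}\label{sym}
q_{\sigma,k}(m)=q_{\sigma+2k/c,\,-k}(1-m),\qquad Q_\sigma(m,y)=Q_\sigma(-m,1/y),
\end{equation}
the first for $m$ near $\frac12$ and the second for $m$ near $0$. All coefficients are meromorphic on $\cM$, so those that vanish on an interval vanish identically.

\emph{Step 2: the first term that depends on $y$.} Suppose that $\sigma$ is the least exponent for which $Q_\sigma$ depends on $y$. Since $Q_0=\rho/\tilde\rho$, we have $\sigma>0$. By minimality and \eqref{sym},
\begin{equation}\label{support}
q_{\sigma',k}\not\equiv0,\ k\ne0\quad\Longrightarrow\quad\sigma'\ge\sigma\ \text{ and }\ \sigma'+2k/c\ge\sigma .
\end{equation}
In particular $Q_\sigma$ is bounded at $y=0$. By \eqref{sym} it is also bounded at $y=\infty$.

From \eqref{division},
\[
\tilde\rho\,(1-Sy)\,Q_\sigma=D_\sigma-\sum_{\sigma'<\sigma}Q_{\sigma'}\wt D_{\sigma-\sigma'},
\]
where terms with $\sigma-\sigma'\notin\Sigma$ are zero. The same formula at lower orders shows that the $Q_{\sigma'}$ with $\sigma'<\sigma$ are holomorphic at $m=0$. So the right side is a Laurent polynomial in $y$, holomorphic at $m=0$, and it vanishes at $(m,y)=(0,1)$. By the bounds just found, it is a polynomial of degree at most one. Therefore
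\[
Q_\sigma=Q_0\Big(f(m)+g(m)\,\frac{Sy}{1-Sy}\Big),
\]
with $f$ and $g$ holomorphic near $0$, $g(0)=0$ and $g\not\equiv0$.

\emph{Step 3: integration.} Take $\delta>0$ small, depending on $\sigma$. For $0<m\le\delta$ and $y=t^{2m/c}$, the function $Q_\sigma$ is bounded. Each $D_{\sigma'}$ and $\wt D_{\sigma'}$ is $O(mLy^{-l'})$, where $\sigma'=2j'+2l'/c$. By \eqref{near}, $\wt D$ is bounded below. Lemma \ref{lem:exp} then gives
\[
Q=\sum_{\sigma'\le\sigma}t^{\sigma'}Q_{\sigma'}+O(t^{\sigma+\eta})\qquad(0<m\le\delta).
\]

By \eqref{away}, $\log Q$ is holomorphic in a fixed neighbourhood of $[\delta,\frac12]$. So we may integrate it from $\delta$ to $\frac12$ along a nearby path, with $\delta\le\re m\le\frac12$, that avoids the finitely many relevant poles. On this path $Q\sim\sum q_{\sigma',k}\,t^{\sigma'}y^k$ uniformly. By \eqref{support}, the terms with $k>0$ are $O(t^{\sigma+2\delta/c})$, and those with $k<0$ are $O(t^{\sigma+1/c})$. Hence on the path
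\[
Q=\sum_{\sigma'\le\sigma}t^{\sigma'}q_{\sigma',0}(m)+O(t^{\sigma+\eta}).
\]

Taking logarithms and adding the two integrals, we obtain constants $C_{\sigma'}$ with
\[
\mathcal I_\Om-\mathcal I_{\tOm}=\sum_{\sigma'\le\sigma}C_{\sigma'}t^{\sigma'}+t^\sigma\int_0^\delta g(m)\,\frac{Sy}{1-Sy}\,dm+O(t^{\sigma+\eta}).
\]
Write $g(m)=g_pm^p+\dots$, with $g_p\ne0$ and $p\ge1$. The substitution $x=2mL/c$ shows that the integral is asymptotic to
\[
g_p\Big(\frac c{2L}\Big)^{p+1}\int_0^\infty\frac{x^p\,dx}{e^x-1}.
\]
This contradicts Corollary \ref{cor:nolog}.
\end{proof}

\section{Recovering the Riemann map}\label{sec6}

We first separate the contributions of the different modes.

\begin{lemma}\label{lem:indep}
The functions $m\mapsto\gamma(\nu_n)$, $n\in\Z$, are algebraically independent over $\C(m)$.
\end{lemma}

\begin{proof}
We use the usual argument for hypergeometric terms (compare \cite{PWZ}). The shift $m\mapsto m+c$ multiplies each $\gamma(\nu_n)$ by a rational function. The zeros of $\gamma(\nu_n)$ fill one half of the progression $-n+c\Z$, and its poles fill the other half, the point $-n$ excepted. For different $n$ these progressions are disjoint.

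Take a shortest linear relation over $\C(m)$ between distinct monomials. Divide it by its first term, to get $1+f_2+\dots+f_N=0$. Shifting by $c$ and subtracting gives a shorter relation, so each $f_i$ is $c$-periodic. But $f_2$ has zeros far out in one direction of some progression $-n+c\Z$, and poles far out in the other. This is impossible.
\end{proof}

\begin{proposition}\label{prop:moduli}
We have $|p_k(m)|=|\tilde p_k(m)|$ for all $k\ge1$ and all real $m$.
\end{proposition}

\begin{proof}
Put $x_n=\gamma(\nu_n)(a^ct)^{2\nu_n}$. By Lemma \ref{lem:T},
\[
\det(1-\Lambda T)=\sum_{F\subset\Z\text{ finite}}(-1)^{|F|}\det(\tau_{nn'})_{n,n'\in F}\prod_{n\in F}x_n .
\]
Let $\Theta_i$ be the part of degree $i$ in $y$. It consists of the terms with
\[
\#\{n\in F:n\ge0\}-\#\{n\in F:n<0\}=i .
\]

Keep in \eqref{division} only the terms with $j=0$. By Lemma \ref{lem:exp}(iii) and Theorem \ref{thm:Q}, $\det(1-\Lambda T)$ and $\det(1-\Lambda\wt T)$ differ by a factor independent of $y$. Hence
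\[
\Theta_i\,\wt\Theta_1=\wt\Theta_i\,\Theta_1\qquad\text{for all }i .
\]
Divide by $(a^{2m}y)^{i+1}$. The coefficient of each power of $t^{2/c}$ is then a polynomial relation over $\C[m]$ between finitely many $\gamma(\nu_n)$. By Lemma \ref{lem:indep}, the identities remain true when the $x_n$ are independent variables.

Set all of these variables equal to zero, except $x_0$ and $x_{-k}$. Then
\[
\Theta_1=-x_0,\qquad\Theta_{-1}=-\tau_{-k,-k}\,x_{-k},\qquad
\Theta_0=1+(\tau_{-k,-k}-\tau_{0,-k}\tau_{-k,0})\,x_0x_{-k}.
\]
So $\tau_{0,-k}\tau_{-k,0}$ is the same for both drums. By Lemma \ref{lem:T}, the polynomials $|p_k|^2$ and $|\tilde p_k|^2$ agree on an interval, and hence on $\R$.
\end{proof}

It remains to recover the phases. We write $\bar\phi(x)=\overline{\phi(\bar x)}$.

\begin{lemma}\label{lem:phase}
Let $\phi$ and $\tilde\phi$ be holomorphic germs vanishing at $0$. Suppose that $|p_k(m)|=|\tilde p_k(m)|$ for all $k$ and all real $m$. Then, for some real $\theta$,
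\[
\tilde\phi(x)=\phi(e^{i\theta}x)\qquad\text{or}\qquad\tilde\phi(x)=\bar\phi(e^{i\theta}x).
\]
\end{lemma}

\begin{proof}
The first non-zero $p_k$ with $k\ge1$ is $m$ times the first non-zero coefficient of $\phi$. So either both germs vanish, or they have the same order $q$ and leading coefficients of equal modulus. After rotating each variable and applying a common dilation, both germs are $x^q/q+O(x^{q+1})$.

Define the local coordinate $v=x+O(x^2)$ by $v^q=x\phi'(x)$, and let $x=g(v)$ be its inverse. Put
\[
P(v)=\frac{vg'(v)}{g(v)},\qquad\Phi(v)=\frac{\phi(g(v))}{v^q}-\log\frac{g(v)}v .
\]
Then $P(0)=1$ and $\Phi(0)=1/q$. The germ $P$ determines $g$, and hence $\phi$. From $v\partial_v\,\phi(g(v))=v^qP$ we get $v\Phi'=1-q\,\phi(g)/v^q$, and then
\begin{equation}\label{affine}
P=\Big(1+\frac vq\,\partial_v\Big)(1-v\Phi').
\end{equation}

Fix a small complex $v\ne0$, and let $k\to\infty$ through multiples of $q$. By Cauchy's formula,
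\[
v^kp_k(k/v^q)=\frac1{2\pi}\int_0^{2\pi}e^{kf(\theta)}d\theta,\qquad f(\theta)=\frac{\phi(ve^{i\theta})}{v^q}-i\theta .
\]
In the limit $v=0$ we have $f=e^{iq\theta}/q-i\theta$. On the real axis, $\re f$ is then maximal exactly at the points $2\pi j/q$, and these are non-degenerate critical points of $f$. So for small $v$ the saddle point method applies. The saddles are given by $ve^{i\theta}=g(\omega v)$ with $\omega^q=1$, and $f''=-q/P(\omega v)$ there. We obtain
\begin{equation}\label{saddle}
v^kp_k(k/v^q)=\frac1{\sqrt{2\pi qk}}\sum_{\omega^q=1}P(\omega v)^{1/2}e^{k\Phi(\omega v)}\big(1+O(k^{-1})\big).
\end{equation}

If two of the germs $\Phi(\omega v)$ coincide, so do the corresponding $P(\omega v)$, by \eqref{affine}. Distinct germs agree at $0$, so their real parts are equal only on a nowhere dense set. Hence there is a small disc of values of $v$ on which a single germ, counted with a positive integer multiplicity, dominates \eqref{saddle}. We choose one such disc for all four of $\phi$, $\bar\phi$, $\tilde\phi$, $\bar{\tilde\phi}$. Call the dominant pairs $(\Phi_i,P_i)$ and their multiplicities $n_i$, for $i=1,\dots,4$ in this order.

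The identity $p_k\bar p_k=\tilde p_k\bar{\tilde p}_k$ is polynomial, so it holds at $m=k/v^q$. Therefore
\[
\frac{n_1n_2}{n_3n_4}\Big(\frac{P_1P_2}{P_3P_4}\Big)^{1/2}e^{k(\Phi_1+\Phi_2-\Phi_3-\Phi_4)}\longrightarrow1 .
\]
The sum in the exponent is small, so it must vanish. The prefactor then equals $1$. Both identities extend to $v=0$, where we see that $n_1n_2=n_3n_4$. Using \eqref{affine} once more, we conclude that
\[
P_1+P_2=P_3+P_4,\qquad P_1P_2=P_3P_4 .
\]
Thus $P_3=P_1$ or $P_3=P_2$. Since $P(\omega v)$ is the germ attached to $\phi(\omega x)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By \eqref{rellich}, either hypothesis implies (A). Proposition \ref{prop:lead} gives $\tilde c=c$ and $\tilde a=a$. By Proposition \ref{prop:moduli} and Lemma \ref{lem:phase}, a rotation or a reflection of the $\zeta$-plane makes the two maps \eqref{riemann} equal near infinity. Their inverses then agree on all of $\{|w|>1\}$, so the two exteriors coincide. Rotations and reflections of the $\zeta$-plane about the origin are isometries of the cone.
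\end{proof}

\begin{remark}\label{rm:plane}
Sections \ref{sec3} and \ref{sec4} are valid for every cone angle. For rational $c$, and in particular for the plane, two obstacles remain.
\begin{itemize}
\item The exponents $2j$ and $2l/c$ overlap. The static terms \eqref{static}, each of which involves finitely many coefficients of the Riemann map, are then added to terms that involve all of them.
\item Lemma \ref{lem:indep} fails. For $c=1$, every $\gamma(\nu_n)$ is a rational multiple of $\gamma(\nu_0)^{\pm1}$.
\end{itemize}
For $c=1$, Proposition \ref{prop:moduli} itself is false, because a translation of the drum changes the moduli $|p_k|$ and preserves the spectrum. A proof for the plane would need translation invariant substitutes for them.
\end{remark}

\end{document}
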